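\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Dehn surgery and discrete deformations]{Dehn surgery and discrete
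deformations of hyperbolic $3$-manifolds in $\PGL(n,\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an orientable cusped hyperbolic $3$-manifold of finite volume. In
$\PGL(2,\C)$, the small deformations of its holonomy which remain discrete come
from Dehn surgery. Guilloux asked whether there are more of them in
$\PGL(n,\C)$. We lift the holonomy through a symmetric power tensored with the
complex conjugate of another one, and find two kinds of new discrete groups near
this lift, with no assumption on $M$.

First, Thurston's Dehn surgery theorem has Zariski dense analogues in higher
rank. For each even $n\geq 6$, every long enough Dehn filling of $M$ has a
locally rigid Anosov representation which is Zariski dense in
$\mathrm{PSp}(n,\C)$ or $\mathrm{PSO}(n,\C)$. In $\mathrm{PSp}(6,\C)$ and in
$\SO(6,3)$, the number of such representations tends to infinity with the length
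of the slopes.

Second, for $n=a^2\geq 9$, the group $\pi_1(M)$ has open sets of Zariski dense,
discrete and faithful representations in a real form of $\SO(n,\C)$. In
$\PGL(n,\C)$ it has holomorphic families of such representations, of dimension
at least $(a-1)^2$ per cusp.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper, $M$ is an orientable hyperbolic $3$-manifold, complete
and of finite volume, with $\nu\geq1$ cusps, and $\Gamma$ is its fundamental
group. We write $\chi(M,G)$ for the space of conjugacy classes of
representations of $\Gamma$ in a Lie group $G$. The restrictions of a
representation to the cusp groups are called its \emph{peripheral
representations}.

For $G=\PGL(2,\C)$, Thurston \cite{Thurston} described the discrete
representations close to the holonomy $\rho_{\mathrm{hyp}}$. Their classes form
a countable set, and apart from $\rho_{\mathrm{hyp}}$ they factor through Dehn
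fillings. Conversely every long enough Dehn filling occurs. This is true for all
$M$, which makes the theorem a main source of closed hyperbolic manifolds.

Guilloux \cite{Guilloux} looked for the corresponding picture in $\PGL(n,\C)$,
around the composition $\rho_{\mathrm{geom}}=r_n\circ\rho_{\mathrm{hyp}}$ with
the $n$-dimensional irreducible representation. Using the coordinates of
Menal-Ferrer and Porti \cite{MFP}, he proved that for $n\geq3$ a generic
deformation has discrete and faithful peripheral representations. He asked
whether peripheral discreteness forces the discreteness of the whole group. This
would give open sets of discrete deformations.

Discrete deformations have since been studied mostly for the inclusion of
$\SO(3,1)$ in $\PGL(4,\R)$ or $\SU(3,1)$. There are explicit families for the
figure-eight knot \cite{Ballas,BPW}. Ballas, Danciger and Lee \cite{BDL} open
the cusps into totally geodesic tori when $M$ is infinitesimally projectively
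rigid rel boundary, a cohomological condition which fails for some manifolds.
Under hypotheses of the same kind, Ballas, Danciger, Lee and Marquis \cite{BDLM}
have announced non-hyperbolic convex projective structures on certain Dehn
fillings. The idea of such \emph{exotic} fillings is theirs. Related examples of
Danciger and Weisman in $\mathrm{PU}(3,1)$ are announced in \cite{Weisman}. In
that paper Weisman proves a general theorem which deduces discreteness from the
dynamics of the peripheral groups, and points out the difficulty of the other
half of Thurston's argument, which is to find the deformations. In larger groups
the usual way to get Zariski dense examples is bending, which needs totally
geodesic surfaces; see for instance \cite{BK}.

We work here around the lifts
$$\rho_0=(r_a\otimes\overline{r_b})\circ\rho_{\mathrm{hyp}},\qquad n=ab,$$
and prove two results which, like Thurston's, hold for every $M$.

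The first is a Dehn surgery theorem in higher rank (theorem \ref{th:surgery}).
For each even $n\geq6$, \emph{every} long enough filling of $M$ has a locally
rigid Anosov representation which is Zariski dense in $\mathrm{PSp}(n,\C)$ or
$\mathrm{PSO}(n,\C)$. In $\mathrm{PSp}(6,\C)$ and in $\SO(6,3)$, the number of
these representations tends to infinity with the slopes. In particular, among
closed orientable hyperbolic $3$-manifolds of bounded volume, all but finitely
many have Zariski dense Anosov representations in these two fixed groups.

The second gives the open sets hoped for in \cite{Guilloux} (theorem
\ref{th:open}). When $a=b\geq3$, the lift $\rho_0$ takes values in a real group
$\SO(p,q)$, and it is a limit of open sets of Zariski dense, discrete and
faithful representations in this group. In $\PGL(n,\C)$ it is a limit of
holomorphic families of such representations, of dimension at least
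$(\sqrt n-1)^2\nu$. For comparison, the expected dimension of
$\chi(M,\PGL(n,\C))$ is $(n-1)\nu$.

The proofs rest on two observations. The lift $\rho_0$ preserves a bilinear
form, and in the Lie algebra of the corresponding group a parity argument rules
out every summand which could carry square-integrable cohomology. So no
hypothesis on $M$ is needed, and after rescaling the peripheral representations
converge to \emph{models} which do not depend on $M$. Next, discreteness can be
read on one exponential sum in $\zeta$ and $\bar\zeta$ attached to the model: it
must have no unexpected zero. We exhibit such sums explicitly. The presence of
$\bar\zeta$ is essential, and we do not decide whether $\rho_{\mathrm{geom}}$
itself has small discrete Zariski dense deformations; see section
\ref{ss:holomorphic}.

\section{Peripheral representations and discreteness}

Many constructions below take place at one cusp. They are to be repeated at each
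cusp, and we omit the index of the cusp.

\subsection{The lifts of the hyperbolic structure}

Lift the holonomy, so that $\Gamma\subset\SL(2,\C)$. We realise $r_a$ on
$V_a=\C[x]/(x^a)$. The matrix
$U_z=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ acts as the
multiplication by $e^{zx}$, the matrix $\mathrm{diag}(t,t^{-1})$ multiplies
$x^k$ by $t^{2k-a+1}$, and the opposite nilpotent element acts by
$F_x:x^k\mapsto k(a-k)x^{k-1}$. Fix $a\geq3$ and $b\geq2$, and set
$$V=V_a\otimes V_b=\C[x,y]/(x^a,y^b),\qquad
\tau(g)=r_a(g)\otimes r_b(\bar g),\qquad \rho_0=\tau|_\Gamma.$$
Put $n=ab$, $m=\lfloor n/2\rfloor$ and $d=a+b-2$. The \emph{basic monomials} are
the $x^ky^l$ with $k<a$ and $l<b$. The only one of degree $d$ is
$x^{a-1}y^{b-1}$. We denote by $X_0$ and $Y_0$ the multiplications by $x$ and
$y$ on $V$.

By Borel's density theorem, the complex Zariski closure of $\rho_0(\Gamma)$ is
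the image $L_0$ of $\SL(2,\C)^2$ under $r_a\otimes r_b$. It is irreducible on
$V$ and preserves a bilinear form. So it lies in a group
$$G=\SO(n,\C)\ \text{ if $a+b$ is even},\qquad
G=\Sp(n,\C)\ \text{ if $a+b$ is odd},$$
which is simple of rank $m$. Under $L_0$, the space $\End(V)$ is the sum of the
modules $W_{\alpha,\beta}=V_{2\alpha+1}\otimes V_{2\beta+1}$ with
$0\leq\alpha<a$ and $0\leq\beta<b$. Taking adjoints acts on $W_{\alpha,\beta}$
by $(-1)^{\alpha+\beta}$. Hence the Lie algebra of $G$ is a sum of $m$ distinct
irreducible modules:
\begin{equation}\label{eq:g}
\g=\bigoplus_{\alpha+\beta\ \mathrm{odd}}W_{\alpha,\beta}.
\end{equation}

When $a=b$, the antilinear involution $\iota:x^ky^l\mapsto x^ly^k$ commutes with
$\tau$. The elements of $G$ which commute with $\iota$ form the real group
$$G_\R=\SO(p,q),\qquad p=\tfrac12a(a+1),\quad q=\tfrac12a(a-1).$$

\subsection{The two theorems}

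Give $V$ a Hermitian norm invariant under $\tau(\SU(2))$, and let
$\sigma_1\geq\sigma_2\geq\cdots$ denote singular values. A function on a finitely
generated group \emph{grows linearly} if it is bounded below by an increasing
affine function of the word length. A representation in $\PGL(V)$ is a
\emph{quasi-isometric embedding} if $\log\sigma_1$, computed on lifts of
determinant $1$, grows linearly. It is (projective) \emph{Anosov} if
$\log(\sigma_1/\sigma_2)$ grows linearly; this agrees with the usual definition
by \cite{KLP,BPS}. For a torsion-free group, either property implies that the
representation is discrete and faithful.

A Dehn filling of $M$ will always be closed, with one slope on each cusp. Its
\emph{length} is that of its shortest slope, measured on fixed cusp sections.
A representation is \emph{locally rigid} if all nearby representations in the
same group are conjugate to it.

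\begin{theorem}\label{th:surgery}
Let $M$ be an orientable cusped hyperbolic $3$-manifold of finite volume.
\begin{enumerate}
\item Let $n\geq6$ be even. The fundamental group of every long enough Dehn
filling of $M$ has a Zariski dense, locally rigid, Anosov representation in
$\mathrm{PSp}(n,\C)$ if $n\equiv2\bmod4$, and in $\mathrm{PSO}(n,\C)$ if
$n\equiv0\bmod4$.
\item In each of the groups $\mathrm{PSp}(6,\C)$ and $\SO(6,3)$, the number of
conjugacy classes of Zariski dense, locally rigid, Anosov representations tends
to infinity with the length of the filling.
\end{enumerate}
\end{theorem}

By the theorem of J\o rgensen and Thurston \cite{Thurston}, a sequence of
distinct closed orientable hyperbolic $3$-manifolds of bounded volume has a
subsequence made of fillings of a single $M$, with lengths tending to infinity.
This gives:

\begin{corollary}
Fix $v$ and $N$. With finitely many exceptions, the fundamental group of a closed
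orientable hyperbolic $3$-manifold of volume at most $v$ has at least $N$
non-conjugate Zariski dense, locally rigid, Anosov representations in
$\mathrm{PSp}(6,\C)$, and at least $N$ in $\SO(6,3)$.
\end{corollary}

\begin{theorem}\label{th:open}
Let $M$ be as in theorem \ref{th:surgery}, with $\nu$ cusps, and let $a=b\geq3$.
\begin{enumerate}
\item Near $[\rho_0]$, the space $\chi(M,\SO(p,q))$ is a manifold of dimension
$m\nu$. Every neighbourhood of $[\rho_0]$ in it contains a non-empty open set of
Zariski dense quasi-isometric embeddings.
\item Every neighbourhood of $[\rho_0]$ in $\chi(M,\PGL(a^2,\C))$ contains a
locally closed complex manifold, of dimension at least $(a-1)^2\nu$, made of
Zariski dense quasi-isometric embeddings.
\end{enumerate}
\end{theorem}

\begin{remark}
We prove density for the complex Zariski topology. A complex Zariski dense
subgroup of a simple complex group is also real Zariski dense, unless it
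normalises a real form, in which case its adjoint traces are real. This does not
happen for the representations constructed for theorem \ref{th:surgery}(1). They
are close to $\rho_0$ with $b=2$, and $\g$ then contains $W_{2,1}$ but not its
conjugate $W_{1,2}$.
\end{remark}

\subsection{Local coordinates}

When working at a cusp $T\times[0,\infty)$, we conjugate by a fixed element of
$\SL(2,\C)$, so that $\pi_1(T)$ consists of elements $p_z=\pm U_z$ indexed by a
lattice $\Lambda\subset\C$. Then $\rho_0(p_z)=\pm\exp(zX_0+\bar zY_0)$. Let
$\rho:\Gamma\to\SL(V)$ be close to $\rho_0$. Taking logarithms on a basis of
$\Lambda$, we find unique commuting $X,Y$ close to $X_0,Y_0$ such that, with the
same signs,
$$\rho(p_z)=\pm\exp(zX+\bar zY).$$
The vectors $X^kY^l\cdot1$, for $k<a$ and $l<b$, still form a basis of $V$. So
the corresponding matrices $X^kY^l$ form a basis of the commutant of $\{X,Y\}$,
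and there are unique combinations $P,Q$ of basic monomials such that
\begin{equation}\label{eq:PQ}
X^a=P(X,Y),\qquad Y^b=Q(X,Y).
\end{equation}
They depend holomorphically on $\rho$, are invariant under conjugation, and
vanish at $\rho_0$.

If $\rho$ takes values in $G$, then $X,Y\in\g$. Taking adjoints in
\eqref{eq:PQ} shows that $P$ has the parity of $a$, and $Q$ that of $b$. Let
$\cL$ be the space of pairs $(P,Q)$ of combinations of basic monomials with these
parities and with
$$\deg P<a,\qquad\deg Q<b.$$
The monomials allowed in $P$ are the $x^{a-1-\alpha}y^\beta$ with $\alpha>\beta$,
and those allowed in $Q$ are the $x^\alpha y^{b-1-\beta}$ with $\alpha<\beta$,
where $(\alpha,\beta)$ runs over the indices of \eqref{eq:g}. So $\dim\cL=m$.
Discarding the terms of higher degree at each cusp defines, near $\rho_0$, a map
$$\Phi:\Hom(\Gamma,G)\to\cL^\nu.$$

\begin{proposition}\label{pr:coord}
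The variety $\Hom(\Gamma,G)$ is smooth at $\rho_0$, and $\Phi$ is a submersion
whose fibres are locally the conjugacy classes.
\end{proposition}

The proof follows the scheme of \cite{MFP} and uses two facts. The first is a
form of Thurston's dimension bound; compare \cite{FG}.

\begin{fact}\label{f:dim}
Let $H$ be $G$ or $\SL(V)$. At any $\rho$ close to $\rho_0$, the variety
$\Hom(\Gamma,H)$ has dimension at least $\dim H+\nu\rk H$. Moreover
$H^1(\Gamma,W_{\alpha,\beta})\neq0$ for each summand of \eqref{eq:g}.
\end{fact}

\begin{proof}
Let $W$ be a self-dual $\Gamma$-module without invariant vectors. As $M$ has
Euler characteristic $0$, the spaces $H^1(\Gamma,W)$ and $H^2(\Gamma,W)$ have the
same dimension. By Poincar\'e duality, the restriction
$H^2(\Gamma,W)\to\bigoplus_TH^2(T,W)$ is onto, and
$\dim H^2(T,W)=\dim H^0(T,W)$. For $W=W_{\alpha,\beta}$ this last number is $1$,
which proves the second claim.

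Take now $W=\mathfrak h$, the Lie algebra of $H$, with the action $\Ad\rho$. The
space $H^0(T,\mathfrak h)$ consists of the odd, respectively traceless,
polynomials in $X,Y$, so it has dimension $\rk H$. The kernel $O$ of the
restriction above thus has dimension $\dim H^1(\Gamma,\mathfrak h)-\nu\rk H$.
Also $Z^1(\pi_1(T),\mathfrak h)$ has dimension $\dim H+\rk H$. This is the
dimension of the variety of commuting pairs in $\mathfrak h$, which is
irreducible \cite{Ric79}. So the scheme $\Hom(\pi_1(T),H)$ is smooth at the
restriction of $\rho$, and all the obstructions to extending a deformation of
$\rho$ over an Artin ring lie in $O$. A local ring with an obstruction theory in
$O$ has dimension at least that of its tangent space minus $\dim O$
\cite[\S11]{Hartshorne}. Here the tangent space has dimension
$\dim H+\dim H^1(\Gamma,\mathfrak h)$, and the first claim follows.
\end{proof}

The second fact is the vanishing theorem of Matsushima--Murakami and Raghunathan
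\cite{MM,Rag}. We give the flat bundle with fibre $W_{\alpha,\beta}$ the usual
metric, induced by an $\SU(2)$-invariant Hermitian product for which the
Hermitian matrices of $\mathfrak{sl}(2,\C)$ act by self-adjoint operators.

\begin{fact}\label{f:L2}
If $\alpha\neq\beta$, every closed square-integrable $1$-form on $M$ with values
in $W_{\alpha,\beta}$ is exact.
\end{fact}

\begin{proof}
Let $A_1,A_2,A_3$ be the actions of an orthonormal basis $e_1,e_2,e_3$ of
infinitesimal translations at a point. By \cite{MM}, a compactly supported
$1$-form $\omega$ satisfies
$$\|d\omega\|^2+\|d^*\omega\|^2\geq\int_M\langle\mathcal H\omega,\omega\rangle,
\qquad
(\mathcal H\omega)(e_i)=\sum_kA_k^2\,\omega(e_i)+\sum_k[A_i,A_k]\,\omega(e_k).$$
The $\SU(2)$-components of $W_{\alpha,\beta}$ have spin $l\leq\alpha+\beta$. On
forms with values in such a component, the first sum is the scalar
$2\alpha(\alpha+1)+2\beta(\beta+1)-l(l+1)$, and the second has its eigenvalues
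among $-l$, $1$ and $l+1$. Hence $\mathcal H\geq(\alpha-\beta)^2\geq1$.

Since $M$ is complete, cutting off shows that a square-integrable form which is
closed and coclosed vanishes. So a closed square-integrable form is an $L^2$
limit of exact forms. It then pairs trivially with all compactly supported closed
$2$-forms, and it is exact by Poincar\'e duality.
\end{proof}

\begin{proof}[Proof of proposition \ref{pr:coord}]
The space $H^1(T,\g)$ has dimension $2m$. It consists of the first order
deformations $(\dot X,\dot Y)$ of the commuting pair $(X_0,Y_0)$, up to
conjugation. Consider the $2m$ deformations
$$(F_x^\alpha Y_0^\beta,\,0)\quad\text{and}\quad(0,\,X_0^\alpha F_y^\beta),
\qquad\alpha+\beta\text{ odd}.$$
On $V_a$, the operator $\sum_{k<a}X_0^kF_x^\alpha X_0^{a-1-k}$ commutes with
$X_0$ and raises degrees by $a-1-\alpha$. It is non-zero, since all its terms
have non-negative entries and the first one is non-zero. So it is a non-zero
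multiple of $X_0^{a-1-\alpha}$. Differentiating \eqref{eq:PQ}, we see that the
two deformations above move $(P,Q)$ in the directions
$$(x^{a-1-\alpha}y^\beta,\,0)\quad\text{and}\quad(0,\,x^\alpha y^{b-1-\beta}).$$
Hence they form a basis of $H^1(T,\g)$. Those which are killed by the projection
to $\cL$ are the first ones with $\beta>\alpha$ and the second ones with
$\alpha>\beta$. For these, $\dot X$ and $\dot Y$ raise degrees by at least $1$.

In coordinates $(z,h)$ on the upper half-space, the class of $(\dot X,\dot Y)$ is
represented on the cusp by the closed form
$$\omega=\Ad\tau(U_z)\,(\dot X\,dz+\dot Y\,d\bar z).$$
At height $h$, the forms $dz$ and $d\bar z$ have norm of order $h$. If $A$ raises
degrees by $k$, then $\Ad\tau(U_z)A$ has norm of order $h^{-k}$. So $\omega$ is
bounded on the cusp when $\dot X$ and $\dot Y$ raise degrees.

A class of $H^1(\Gamma,\g)$ in the kernel of $d\Phi$ is therefore represented by
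a bounded form. As $M$ has finite volume and $\alpha\neq\beta$ in \eqref{eq:g},
fact \ref{f:L2} shows that the class vanishes. So $d\Phi$ embeds $H^1(\Gamma,\g)$
in $\cL^\nu$, and the tangent space $Z^1(\Gamma,\g)$ has dimension at most
$\dim G+m\nu$. By fact \ref{f:dim} there is equality and $\rho_0$ is a smooth
point. Thus $d\Phi$ is onto, and its kernel is the tangent space to the conjugacy
class.
\end{proof}

We fix a holomorphic local section $u\mapsto\rho^u$ of $\Phi$ through $\rho_0$.
When $a=b$, the map $\Phi$ intertwines conjugation by $\iota$ with the involution
$(P,Q)\mapsto(\bar Q(y,x),\bar P(y,x))$, whose fixed set is a real form
$\cL_\R$ of $\cL$. We then take for our section the complexification of a real
one, so that $\rho^u$ has values in $G_\R$ for $u\in\cL_\R^\nu$.

Finally, a projective representation close to $\rho_0$ lifts uniquely to a linear
one close to $\rho_0$. Since $L_0$ is connected and irreducible, $\rho_0$ is not
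conjugate to its twist by a non-trivial character of finite order. So near
$\rho_0$ we need not distinguish linear and projective conjugacy classes.

\subsection{Zariski closures}

\begin{lemma}\label{l:zar}
Let $H$ be $G$ or $\SL(V)$, and let $\rho_*:\Gamma\to H$ be close to $\rho_0$,
with connected Zariski closure $L_*$. Suppose that $\rho_j\to\rho_*$ in
$\Hom(\Gamma,H)$ and that no $\rho_j$ is Zariski dense. Then there are a
connected semisimple group $L$, with $L_*\subset L\subsetneq H$, and elements
$g_j\to1$ of $H$, such that $g_j\rho_jg_j^{-1}$ has values in $L$ along a
subsequence.
\end{lemma}

\begin{proof}
The group $\rho_j(\Gamma)$ is infinite, since some element has an eigenvalue off
the unit circle. Along a subsequence, the Lie algebras $\mathfrak s_j$ of the
Zariski closures converge to a subalgebra $\mathfrak s\neq0,\mathfrak h$
normalised by $L_*$. A subalgebra of $\mathfrak{sl}(V)$ which is irreducible on
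$V$ is semisimple. This applies to $\mathfrak s+\mathfrak l_*$, so its ideal
$\mathfrak s$ is semisimple. The conjugates of a semisimple subalgebra form an
open set among the subalgebras of the same dimension \cite{Ric67}. Hence
$\Ad(g_j)\mathfrak s_j=\mathfrak s$ for some $g_j\to1$. Let $L$ be the identity
component of the normaliser of $\mathfrak s$. It contains $L_*$, so it is
semisimple, and it is proper because $H$ is simple. The images of generators of
$\Gamma$ under $g_j\rho_jg_j^{-1}$ normalise $\mathfrak s$ and converge to
elements of $L$. So they eventually lie in $L$.
\end{proof}

For such an $L$, let $\mathcal S_L$ be the germ at $\rho_*$ of the set of
representations $e^A\rho\,e^{-A}$, with $A\in\mathfrak l^\perp$ small and
$\rho\in\Hom(\Gamma,L)$ close to $\rho_*$. This parametrisation is injective on
tangent spaces. So $\mathcal S_L$ is an analytic germ, with tangent space
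$B^1(\Gamma,\mathfrak l^\perp)\oplus Z^1(\Gamma,\mathfrak l)$.

\begin{fact}\label{f:zar}
\begin{enumerate}
\item Near $\rho_0$, the representations in $G$ which are not Zariski dense lie
in a proper analytic subset of $\Hom(\Gamma,G)$.
\item Let $\rho_*$ be close to $\rho_0$ and Zariski dense in $G$. Near $\rho_*$,
the representations in $\SL(V)$ which are not Zariski dense lie in
$\mathcal S_G$, which is smooth of dimension $n^2-1+m\nu$.
\item If $b=2$ or $a=b=3$, the Lie algebra of a group $L$ with
$L_0\subset L\subsetneq G$ lies in
$\mathfrak{sl}(V_a)\otimes1+1\otimes\mathfrak{sl}(V_b)$.
\end{enumerate}
\end{fact}

\begin{proof}
(1) If $L_0\subset L\subsetneq G$, then $\mathfrak l$ is a sum of some of the
modules in \eqref{eq:g}. So there are finitely many connected $L$. Each
$\mathcal S_L$ is proper, because $H^1(\Gamma,\mathfrak l^\perp)\neq0$ by fact
\ref{f:dim}.

(2) The subalgebra $\g$ is maximal in $\mathfrak{sl}(V)$. The smoothness and the
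dimension come from proposition \ref{pr:coord}.

(3) Let $b=2$. The elements of $\g$ preserving both $V_a\otimes1$ and
$V_a\otimes y$ form a copy of $\mathfrak{gl}(V_a)$, which meets
$W_{\alpha,\beta}$ along its summand $V_{2\alpha+1}$. Suppose that $\mathfrak l$
contains some $W_{\alpha,1}$ with $\alpha\geq2$. As $\alpha$ is even,
$\mathfrak l\cap\mathfrak{sl}(V_a)$ contains the principal $\mathfrak{sl}_2$ and
does not preserve its bilinear form. By Dynkin \cite{Dynkin}, a proper subalgebra
of $\mathfrak{sl}_a$ containing the principal $\mathfrak{sl}_2$ is
$\mathfrak{sl}_2$, $\mathfrak{so}_a$, $\mathfrak{sp}_a$ or $\mathfrak g_2$, and
all of these preserve that form. So $\mathfrak l\supset\mathfrak{sl}(V_a)$. Then
$\mathfrak l$ meets every summand of \eqref{eq:g}, and $\mathfrak l=\g$.

For $a=b=3$, we have $\g=\mathfrak l_0\oplus W_{2,1}\oplus W_{1,2}$. An algebra
strictly between $\mathfrak l_0$ and $\g$ would be semisimple of dimension $21$
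and irreducible on $\C^9$. It cannot be simple, since $\mathfrak{so}_7$ and
$\mathfrak{sp}_6$ have no irreducible representation of dimension $9$. So it
would lie in $\mathfrak{sl}_3\oplus\mathfrak{sl}_3$, which has dimension $16$.
\end{proof}

\subsection{A criterion for discreteness}

As $z\to\infty$, the class $[\rho_0(p_z)]$ in $\mathbf P(\End V)$ tends to that
of the rank one operator $\Omega=X_0^{a-1}Y_0^{b-1}$. The following criterion
asks that this persist under deformation, away from the kernel. It is in the
spirit of the much more general theorem of \cite{Weisman}. We give a direct
proof.

\begin{proposition}\label{pr:crit}
Let $\rho_j\to\rho_0$ in $\Hom(\Gamma,\SL(V))$. At each cusp, let
$K_j\subset\Lambda$ be a subgroup such that $\rho_j(p_z)=\pm1$ for $z\in K_j$.
Let $\Gamma_j$ be the quotient of $\Gamma$ by the normal closure of these $p_z$.
Assume that at each cusp:
\begin{itemize}
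\item[(R)] if, along a subsequence, $z_j\in\Lambda$ satisfies $|z_j|\to\infty$
and $|z_j|=O(\dist(z_j,K_j))$, then $[\rho_j(p_{z_j})]\to[\Omega]$.
\end{itemize}
Let $\mu$ be $\log\sigma_1$ or $\log(\sigma_1/\sigma_2)$. For $j$ large, if
$\mu\circ\rho_j$ grows linearly on each $\Lambda/K_j$, then it grows linearly on
$\Gamma_j$.
\end{proposition}

We use an elementary version of the avalanche principle of Goldstein and Schlag
\cite{GS}.

\begin{lemma}\label{l:aval}
For each $c\in(0,1]$ there is $\delta>0$ with the following property. If
$A_1,\dots,A_r\in\SL(V)$ satisfy $\sigma_2(A_k)\leq\delta\,\sigma_1(A_k)$ and
$\|A_kA_{k+1}\|\geq c\,\|A_k\|\,\|A_{k+1}\|$, then, for both choices of $\mu$,
$$\mu(A_k)\geq1\quad\text{and}\quad
\mu(A_1\cdots A_r)\geq\tfrac12\sum_k\mu(A_k).$$
\end{lemma}

\begin{proof}
Take $\delta\leq c^2/20$. The singular value decomposition gives
$B_k:=A_k/\|A_k\|=v_k\otimes\phi_k+R_k$, where $v_k$ and $\phi_k$ have norm $1$,
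$\|R_k\|\leq\delta$, and the image of $R_k$ is orthogonal to $v_k$. Then
$|\phi_k(v_{k+1})|\geq c-2\delta\geq c/2$. If $v$ is a unit vector and
$t=|\phi_k(v)|\geq c/4$, we get
$$t\leq\|B_kv\|\leq t+\delta,\qquad
|\phi_{k-1}(B_kv)|\geq\tfrac c2t-\delta\geq\tfrac c4\|B_kv\|.$$
By descending induction, $\|A_1\cdots A_r\|\geq(c/4)^r\prod\|A_k\|$. Since
$\sigma_1/\sigma_2=\|A\|^2/\|\wedge^2A\|$, both choices of $\mu$ satisfy
$\mu(A_1\cdots A_r)\geq\sum_k\bigl(\mu(A_k)-2\log(4/c)\bigr)$. Both also satisfy
$\mu(A_k)\geq\frac1n\log(1/\delta)$. It remains to take $\delta$ small enough.
\end{proof}

\begin{proof}[Proof of proposition \ref{pr:crit}]
Let $o\in\mathbf H^3$ be the point fixed by $\SU(2)$, and put
$|g|=\dist(o,go)$. Then
\begin{equation}\label{eq:norm}
\|\tau(g)\|=e^{d|g|/2},\qquad(\sigma_1/\sigma_2)(\tau(g))=e^{|g|}.
\end{equation}
Choose a $\Gamma$-invariant family of disjoint open horoballs, centred at the
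parabolic points and not containing $o$. Choose $D$ so that their complement is
within $D$ of $\Gamma o$, and so that the horosphere preserved by each
$\pi_1(T)$ is within $D$ of $\pi_1(T)o$. Put $c=\frac12e^{-3dD}$, let $\delta$ be
given by lemma \ref{l:aval}, and fix $R$ with $e^{2D-R}\leq\delta/2$.

Represent an element of $\Gamma_j$ by some $\gamma\in\Gamma$ with $|\gamma|$
minimal. We cut the segment $[o,\gamma o]$ as follows. Set $q_0=o$. As long as
$\dist(q_{k-1},\gamma o)\geq R$, let $q_k$ be the first point outside the
horoballs which lies at least $R$ beyond $q_{k-1}$. Choose $\gamma_k\in\Gamma$
with $\dist(\gamma_ko,q_k)\leq D$ and $\gamma_0=1$, and put
$g_k=\gamma_{k-1}^{-1}\gamma_k$. Then $\gamma=g_1\cdots g_rg$ with
$|g|\leq R+D$, and
\begin{equation}\label{eq:pieces}
|g_k|\geq R-2D,\qquad|g_kg_{k+1}|\geq|g_k|+|g_{k+1}|-6D.
\end{equation}

We claim that the distance from $[\rho_j(g_k)]$ to $[\rho_0(g_k)]$ tends to $0$
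as $j\to\infty$, uniformly in $\gamma$ and $k$. Let $\mathcal F$ be the finite
set of elements $h\in\Gamma$ with $|h|\leq R+2D$. Either $g_k\in\mathcal F$, or
$q_k$ is the exit point of a horoball, which the segment enters at a point $q'$
within $R$ of $q_{k-1}$. In the second case there are $\eta\in\Gamma$, a cusp and
$z\in\Lambda$ such that $\eta o$ and $\eta p_zo$ are within $D$ of $q'$ and of
$q_k$ respectively. So $g_k\in\mathcal Fp_z\mathcal F$. Moreover
$\gamma=\eta p_z\eta'$ with $|\eta|+|p_z|+|\eta'|\leq|\gamma|+4D$. The minimality
of $\gamma$ then gives $|p_z|\leq|p_{z+z'}|+4D$ for all $z'\in K_j$. As
$|p_z|=2\log(1+|z|)+O(1)$, we get
$$1+|z|\leq C\bigl(1+\dist(z,K_j)\bigr),$$
with $C$ independent of $j$ and $\gamma$. By (R) and the convergence
$\rho_j\to\rho_0$, the distance from $[\rho_j(p_z)]$ to $[\rho_0(p_z)]$ tends to
$0$ uniformly over such $z$. Since $\mathcal F$ is finite, the claim follows.

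The functions $\sigma_2/\sigma_1$ and $\|AB\|/(\|A\|\,\|B\|)$ are continuous on
the compact space $\mathbf P(\End V)$ and on its square. By \eqref{eq:norm},
\eqref{eq:pieces} and the claim, lemma \ref{l:aval} applies to the matrices
$\rho_j(g_k)$ for $j$ large. Fix such a $j$. Each $g_k$ lies in $\mathcal F$ or
in some $\mathcal Fp_z\mathcal F$, and $\mu(\rho_j(g_k))\geq1$. So the growth
hypothesis gives $c_j>0$ such that $\mu(\rho_j(g_k))$ is at least $c_j$ times the
word length of $g_k$ in $\Gamma_j$. Summing over $k$ concludes the proof, as the
last factor $g$ stays in a finite set.
\end{proof}

\section{Rescaling the cusps}

\subsection{Models and their exponential sums}

We call an element $u=(P,Q)$ of $\cL$ a \emph{model}. The polynomials $x^a-P$ and
$y^b-Q$ have the coprime leading terms $x^a$ and $y^b$. So the basic monomials
form a basis of the algebra
$$\mathcal A_u=\C[x,y]/(x^a-P,\ y^b-Q).$$
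Let $X_u,Y_u$ be the matrices of the multiplications by $x,y$ in this basis.
Their joint eigenvalues are the solutions of $x^a=P$, $y^b=Q$, and form the
\emph{spectrum} of $u$. The \emph{corner} of a matrix is its entry in the column
of $1$ and the row of $x^{a-1}y^{b-1}$.

\begin{definition}
The \emph{exponential sum} of a model $u$ is the function $f_u$ which sends
$\zeta\in\C$ to the corner of $\exp(\zeta X_u+\bar\zeta Y_u)$.
\end{definition}

\begin{fact}\label{f:sum}
Let $f$ be a real analytic function on $\C$ such that
$\partial^af=P(\partial,\bar\partial)f$,
$\bar\partial^bf=Q(\partial,\bar\partial)f$, and $f=O(|\zeta|^d)$ at $0$. Then
$f$ is a multiple of $f_u$.
\end{fact}

\begin{proof}
The map $h\mapsto h(\partial,\bar\partial)f(0)$ is a linear form on
$\mathcal A_u$. It kills all the basic monomials except $x^{a-1}y^{b-1}$, and its
value on $e^{\zeta x+\bar\zeta y}$ is $f(\zeta)$.
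\end{proof}

The two differential equations hold in particular for
$\zeta\mapsto e^{\zeta x+\bar\zeta y}$, when $(x,y)$ is a point of the spectrum.

Let $\lambda\in\C^*$ act on pairs of polynomials by
$$\lambda\cdot(P,Q)=\bigl(\lambda^aP(x/\lambda,y/\bar\lambda),\
\bar\lambda^bQ(x/\lambda,y/\bar\lambda)\bigr).$$
This action preserves $\cL$ and $\cL_\R$, and contracts them to $0$ as
$\lambda\to0$. On $\cL^\nu$ we allow one $\lambda$ per cusp.

\begin{definition}
Let $\rho_j\to\rho_0$ in $\Hom(\Gamma,\SL(V))$, with peripheral data
$X_j,Y_j,P_j,Q_j$ at some cusp, and let $\lambda_j\to0$ in $\C^*$. The sequence
is \emph{asymptotic to the model $u$ at scale $\lambda_j$} if
$\lambda_j^{-1}\cdot(P_j,Q_j)\to u$.
\end{definition}

The terms of degree $\geq a$ in $P_j$ and $\geq b$ in $Q_j$ tend to $0$, and
$\lambda_j^{-1}$ does not increase them. So only the terms of low degree matter.
In particular $\rho^{\lambda_j\cdot u_j}$ is asymptotic to $u$ whenever
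$u_j\to u$. Thus \emph{every model occurs, for every $M$}.

For such a sequence, the \emph{rescaled matrices} $X_j',Y_j'$ are the matrices of
$X_j/\lambda_j$ and $Y_j/\bar\lambda_j$ in the basis
$(X_j/\lambda_j)^k(Y_j/\bar\lambda_j)^l\cdot1$. We put
$E_j(\zeta)=\exp(\zeta X_j'+\bar\zeta Y_j')$ and denote its corner by
$f_j(\zeta)$. The matrix of $\rho_j(p_z)$ in this basis is $\pm E_j(\lambda_jz)$.

\begin{lemma}\label{l:conv}
The rescaled matrices converge to $X_u,Y_u$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be a joint eigenvalue of $X_j,Y_j$. Then $t=\max(|x|,|y|)$ tends to
$0$. If for instance $t=|x|$, the relation $x^a=P_j(x,y)$ gives
$$t^a\leq o(1)\,t^a+C\sum_{k<a}|\lambda_j|^{a-k}t^k.$$
So $t=O(|\lambda_j|)$, and the spectral radii of $X_j',Y_j'$ are bounded.

Write $(P_j',Q_j')=\lambda_j^{-1}\cdot(P_j,Q_j)$. For $R$ large, consider the
Banach algebra of power series with norm
$\|\sum h_{kl}x^ky^l\|=\sum|h_{kl}|R^{k+l}$. We may assume that
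$\|P_j'\|\leq R^a/2$, that $\|Q_j'\|\leq R^b/2$, and that $R$ exceeds the
spectral radii of $X_j',Y_j',X_u,Y_u$. Sort the terms of a series as
$h=\pi h+x^ah_1+y^bh_2$, where $\pi h$ is a combination of basic monomials and
$h_2$ has degree less than $a$ in $x$. The operator $S_jh=P_j'h_1+Q_j'h_2$ has
norm at most $1/2$. The series $h$ and $\pi h+S_jh$ take the same value at
$(X_j',Y_j')$. By iteration, so do $h$ and $\pi(1-S_j)^{-1}h$. The columns of
$X_j'$ are therefore the vectors $\pi(1-S_j)^{-1}(x^{k+1}y^l)$, and similarly for
$Y_j'$. The same formula holds for $X_u,Y_u$, with the limit of the operators
$S_j$.
\end{proof}

\begin{lemma}\label{l:corner}
Let $\rho_j$ be asymptotic to $u$ at scale $\lambda_j$. Let $K_j\subset\Lambda$
be subgroups such that $Z=\lambda_jK_j$ does not depend on $j$. Suppose that for
each $\epsilon>0$ there is $c>0$ such that, for $j$ large,
\begin{equation}\label{eq:star}
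|f_j(\zeta)|\geq c\,\|E_j(\zeta)\|\quad\text{whenever}\quad
\dist(\zeta,Z)\geq\epsilon.
\end{equation}
Then condition \textup{(R)} holds.
\end{lemma}

\begin{proof}
Let $z_j$ be as in (R), and put $\zeta_j=\lambda_jz_j$. We have
$|\zeta_j|=O(\dist(\zeta_j,Z))$. So, along a subsequence, either
$\dist(\zeta_j,Z)$ is bounded below or $\zeta_j\to0$.

Write $\rho_j(p_{z_j})$ in the basis $X_j^kY_j^l\cdot1$, which converges to the
monomial basis. Up to a phase, the entry from a monomial of degree $e$ to a
monomial of degree $e'$ is $|\lambda_j|^{e-e'}$ times the same entry of
$E_j(\zeta_j)$. So the corner has modulus $|\lambda_j|^{-d}|f_j(\zeta_j)|$, and
every other entry is $O(|\lambda_j|^{1-d}\|E_j(\zeta_j)\|)$. In the first case,
\eqref{eq:star} shows that the corner dominates, that is
$[\rho_j(p_{z_j})]\to[\Omega]$.

In the second case, $\rho_j$ is asymptotic to the zero model at scale $1/z_j$. We
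repeat the computation at this scale, with $\zeta=1$. By lemma \ref{l:conv}, the
rescaled matrix converges to $\exp(X_0+Y_0)$. Its corner is non-zero, so the
conclusion is the same.
\end{proof}

\subsection{Proof of theorem \ref{th:open}}

Let $a=b\geq3$. We use the model $u_*\in\cL_\R$ with equations
$$x^a=y^{a-2},\qquad y^a=x^{a-2}.$$
Here $d=2a-2$. The spectrum consists of the origin and of two sets of $d$ simple
points,
$$S_+=\{(x,\bar x):x^d=1\},\qquad S_-=\{(x,-\bar x):x^d=(-1)^a\}.$$
The exponent $\zeta x+\bar\zeta y$ is real on $S_+$ and imaginary on $S_-$.

\begin{lemma}\label{l:pos}
Up to a constant factor, $f_{u_*}$ is positive on $\C^*$, and the $d$
exponentials attached to $S_+$ all occur in it with coefficient $1$.
\end{lemma}

\begin{proof}
Consider
$$g(\zeta)=\sum_{S_+}e^{\zeta x+\bar\zeta y}
+(-1)^{a-1}\sum_{S_-}e^{\zeta x+\bar\zeta y}.$$
For $k+l<d$, the derivative $\partial^k\bar\partial^lg(0)$ is zero if $k\neq l$,
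and equals $d\,(1+(-1)^{a-1+k})$ if $k=l$. So the Taylor polynomial $g_0$ of $g$
of degree less than $d$ is a combination of the $|\zeta|^{2k}$ with $k\leq a-3$.
It is killed by $\partial^{a-2}$ and by $\bar\partial^{a-2}$. By fact
\ref{f:sum}, $g-g_0$ is a multiple of $f_{u_*}$.

The sets $S_\pm$ are symmetric about the origin. Writing the exponents as $s$ on
$S_+$ and as $is$ on $S_-$, with $s$ real, we get
$$g-g_0=\sum_{S_+}\ \sum_{k\geq a-1}\frac{s^{2k}}{(2k)!}
+\sum_{S_-}\ (-1)^{a-1}\sum_{k\geq a-1}\frac{(-1)^ks^{2k}}{(2k)!}.$$
The first sum is positive for $\zeta\neq0$. Each term of the second is
non-negative, because a Taylor remainder of the cosine has the sign of its first
term.
\end{proof}

Let $\rho_j$ be asymptotic to $u_*$. By lemma \ref{l:conv}, the rescaled matrices
have $d$ simple joint eigenvalues $(x_k,y_k)$ converging to the points of $S_+$.
We index them cyclically and put $\ell_k(\zeta)=\zeta x_k+\bar\zeta y_k$, leaving
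out the index $j$. The limits of the $\ell_k$ are real linear forms, placed at
the vertices of a regular polygon.

\begin{lemma}\label{l:walls}
Suppose that, at each cusp, $\rho_j$ is asymptotic to $u_*$ and each
$\ell_{k+1}-\ell_k$ vanishes on some real line of $\C$. Then $\rho_j$ is a
quasi-isometric embedding for $j$ large.
\end{lemma}

\begin{proof}
We check \eqref{eq:star} with $Z=0$. On compact subsets of $\C^*$, it follows
from lemmas \ref{l:conv} and \ref{l:pos}.

Let $\Pi_k$ be the spectral projector of $(x_k,y_k)$, and $c_k$ its corner. The
$\Pi_k$ converge, and the $c_k$ have a common non-zero limit by lemma
\ref{l:pos}. For $|\zeta|=1$ and $j$ large, the matrix
$(\zeta X_j'+\bar\zeta Y_j')(1-\sum\Pi_k)$ is bounded and its eigenvalues have
real part at most $1/4$. So, uniformly in $j$ and $\zeta\in\C$,
$$E_j(\zeta)=\sum_ke^{\ell_k(\zeta)}\Pi_k+O(e^{|\zeta|/2}).$$
Put $h=\max_k\re\ell_k(\zeta)$. As $d\geq4$, we have $h\geq|\zeta|$. There is a
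constant $\epsilon>0$ such that, for each $\zeta$, all the $\re\ell_k(\zeta)$
except two consecutive ones are at most $h-\epsilon|\zeta|$. Hence, after
decreasing $\epsilon$ and for a suitable $k$,
$$\|E_j(\zeta)\|=O(e^h),\qquad
f_j(\zeta)=c_ke^{\ell_k(\zeta)}+c_{k+1}e^{\ell_{k+1}(\zeta)}
+O(e^{h-\epsilon|\zeta|}).$$
By hypothesis, $\ell_{k+1}-\ell_k$ takes its values in a real line, and this line
tends to $\R$. If $|\re(\ell_{k+1}-\ell_k)(\zeta)|\leq1$, the two main terms thus
have almost the same argument. Otherwise one is at least twice as large as the
other. In both cases their sum has modulus at least a fixed multiple of $e^h$.
This proves \eqref{eq:star} for $|\zeta|$ large.

Finally $\rho_j(p_z)$ has spectral radius at least $e^{|\lambda_jz|}$. We
conclude by lemma \ref{l:corner} and proposition \ref{pr:crit}, with $K_j=0$ and
$\mu=\log\sigma_1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:open}]
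(1) By proposition \ref{pr:coord}, $\Phi$ gives a chart of $\chi(M,G_\R)$ with
values in $\cL_\R^\nu$. For a representation in $G_\R$, the involution $\iota$
conjugates $X/\lambda$ to $Y/\bar\lambda$. So the rescaled spectrum is invariant
under $(x,y)\mapsto(\bar y,\bar x)$. This map fixes the points of $S_+$, hence
also the simple eigenvalues close to them. The forms $\ell_k$ are therefore real,
and each $\ell_{k+1}-\ell_k$ vanishes on a line.

Since lemma \ref{l:walls} applies to all sequences, there are a neighbourhood
$\mathcal U$ of $u_*$ in $\cL_\R$ and $\lambda_0>0$ such that
$\rho^{\lambda\cdot u}$ is a quasi-isometric embedding for all
$u\in\mathcal U^\nu$ and $0<|\lambda|<\lambda_0$. This is an open set with
$[\rho_0]$ in its closure. The real points of a proper complex analytic subset
are closed and nowhere dense. So fact \ref{f:zar}(1) gives the Zariski density on
an open dense part of this set.

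(2) Choose among these representations a sequence
$\rho_j=\rho^{\lambda_j\cdot u_j}$, Zariski dense in $G$, with $\lambda_j\to0$
and $u_j\to u_*$ at each cusp. Let $\zeta_k$ be a unit vector in the kernel of
$\ell_{k+1}-\ell_k$. For fixed $j$, the forms $\ell_k$, taken at scale
$\lambda_j$, extend holomorphically to the representations
$\rho:\Gamma\to\SL(V)$ close to $\rho_j$. Let $\mathcal Z_j$ be the germ at
$\rho_j$ defined by the $d\nu$ holomorphic equations
$$(\ell_{k+1}-\ell_k)(\zeta_k)=0.$$
It is invariant under conjugation, and fact \ref{f:dim} gives
$$\dim\mathcal Z_j\geq n^2-1+(n-1-d)\nu=n^2-1+(a-1)^2\nu.$$
For $j$ large, all the points of $\mathcal Z_j$ close enough to $\rho_j$ are
quasi-isometric embeddings. Otherwise we could pick exceptions so close to the
$\rho_j$ that they form a sequence asymptotic to $u_*$, contradicting lemma
\ref{l:walls}.

By fact \ref{f:zar}(2), the points of $\mathcal Z_j$ which are not Zariski dense
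lie in the smooth germ $\mathcal S_G$, of dimension $n^2-1+m\nu$. We claim that
$\mathcal S_G\not\subset\mathcal Z_j$ for $j$ large. Evaluate
$(\ell_2-\ell_1)(\zeta_1)$ at $\rho^{\lambda_j\cdot u}$, for $u$ in a fixed small
ball of $\cL^\nu$ around $u_*$. By lemma \ref{l:conv}, these holomorphic
functions of $u$ converge, up to sign, to the analogous function of the model
$u$. The limit is not identically zero, because replacing $u_*$ by
$e^{i\theta}\cdot u_*$ rotates the kernel of $\ell_2-\ell_1$. So, for $j$ large,
the function does not vanish identically near $u_j$. This proves the claim.

As $m\leq(a-1)^2$, it follows that
$\dim(\mathcal S_G\cap\mathcal Z_j)<\dim\mathcal Z_j$. Take the smooth points of
a component of $\mathcal Z_j$ of maximal dimension which lie outside
$\mathcal S_G$. The group $\PGL(V)$ acts freely and properly on irreducible
representations, so their classes contain the required manifold.
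\end{proof}

\subsection{From a model to Dehn fillings}

Write $\zeta=t+i\theta$, and put $s=x+y$ and $\kappa=x-y$, so that
$$\zeta x+\bar\zeta y=st+i\kappa\theta.$$
We will rescale so that the slope to be filled becomes $2\pi i$. Then $\kappa$
counts the turns of an eigenvalue along the slope, and $s$ measures its
stretching along the core of the filling. The spectrum of a model is symmetric
about the origin, and so is the joint spectrum of a commuting pair in $\g$.

\begin{definition}
A model $u$ is a \emph{filling model} if:
\begin{enumerate}
\item[(F1)] its spectrum has $n$ distinct points, exactly one of them maximises
$\re s$, and the exponential attached to this point occurs in $f_u$;
\item[(F2)] the values of $\kappa$ on the spectrum lie all in $\Z$ or all in
$\Z+\frac12$, and the values of $\kappa$ at $m$ points representing the pairs of
opposite non-zero points are local coordinates on $\cL$ near $u$;
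\item[(F3)] $f_u$ has no zero outside $2\pi i\Z$.
\end{enumerate}
It is \emph{exotic} if, in the coordinates $(x,y)$, its spectrum is not the
product of a set of $a$ numbers by a set of $b$ numbers.
\end{definition}

\begin{proposition}\label{pr:fill}
A filling model $u$ provides, for every long enough Dehn filling of $M$, a
locally rigid Anosov representation of its fundamental group in $\mathrm PG$.
Distinct models give non-conjugate representations for long enough fillings. If
$a=b$ and $u\in\cL_\R$, the representation takes values in $\mathrm PG_\R$. If
$u$ is exotic, and $b=2$ or $a=b=3$, it is Zariski dense.
\end{proposition}

\begin{proof}
\emph{Construction.} At each cusp, let $z\in\Lambda$ be the slope, and put
$\lambda=2\pi i/z$. Consider $\rho^{\lambda\cdot v}$, for $v$ in a small closed
ball of $\cL^\nu$ around $(u,\dots,u)$. Lemma \ref{l:conv} applies to every
convergent sequence in this ball. So, as the length of the filling tends to
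infinity, the rescaled matrices converge to $X_v,Y_v$ uniformly in $v$. Their
joint eigenvalues are thus simple and holomorphic in $v$. The values of $\kappa$
define a holomorphic map from the ball to $\C^{m\nu}$, which converges uniformly
to the coordinate system of (F2). For long fillings, this map is therefore
injective on a fixed smaller ball. There it takes the values prescribed by $u$ at
a unique point $v_\lambda$, and $v_\lambda\to(u,\dots,u)$.

Let $\rho=\rho^{\lambda\cdot v_\lambda}$. The matrix of $\rho(p_z)$ is
$\pm\exp(2\pi i(X'-Y'))$. As $X'-Y'$ is diagonalisable, (F2) shows that it equals
$\pm1$. So $\rho$ defines a representation of the filling in $\mathrm PG$.

\emph{Rigidity and reality.} A nearby representation of the filling lifts to a
conjugate of $\rho^{\lambda\cdot v}$, with $v$ close to $v_\lambda$. Its values
of $\kappa$ lie in $\frac12\Z$, so they are unchanged, and $v=v_\lambda$. If
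$u\in\cL_\R$, the same argument applies to the image of $v_\lambda$ under the
real structure, which changes $\kappa$ into $-\bar\kappa$. Then
$v_\lambda\in\cL_\R^\nu$. Distinct models eventually give distinct values of the
conjugacy invariant $\Phi(\rho)=\lambda\cdot v_\lambda$.

\emph{The Anosov property.} Take any sequence of fillings with lengths tending to
infinity. Let $\rho_j$ be the representations just built, and let $K_j$ be
generated by the slope, so that $Z=2\pi i\Z$. Since
$E_j(\zeta+2\pi i)=\pm E_j(\zeta)$, it suffices to check \eqref{eq:star} for
$|\theta|\leq\pi$. For bounded $t$, it follows from lemma \ref{l:conv} and (F3).
Let $\ell$ and $\Pi$ be the exponent and the projector of the eigenvalue which
converges to the dominant point of (F1). For $t\geq0$, we have uniformly in $j$
$$E_j(\zeta)=e^{\ell(\zeta)}\bigl(\Pi+O(e^{-\epsilon t})\bigr),$$
with $\epsilon>0$, and the corner of $\Pi$ has a non-zero limit. The same holds
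for $t\leq0$ with the opposite point. This proves \eqref{eq:star}. It also shows
that, for fixed $j$, the function $\log(\sigma_1/\sigma_2)\circ\rho_j$ grows
linearly on the cyclic group $\Lambda/K_j$, whose word length is proportional to
$|t|$. By lemma \ref{l:corner} and proposition \ref{pr:crit}, $\rho_j$ is an
Anosov representation of the filling for $j$ large.

\emph{Zariski density.} Suppose that it fails along a sequence. By lemma
\ref{l:zar} and fact \ref{f:zar}(3), after passing to a subsequence and
conjugating by elements tending to $1$, we have
$$X_j=A\otimes1+1\otimes A',\qquad Y_j=B\otimes1+1\otimes B'.$$
Here $A$ and $B'$ tend to regular nilpotent matrices, while $B$ and $A'$ tend to
$0$. As $B$ commutes with $A$, and $A'$ with $B'$, we have $B=\phi(A)$ and
$A'=\psi(B')$ for polynomials $\phi,\psi$ of bounded degree tending to $0$. If
$\xi_k$ and $\eta_l$ are the eigenvalues of $A$ and $B'$, the joint eigenvalues
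of $X_j,Y_j$ are
$$w_{kl}=\bigl(\xi_k+\psi(\eta_l),\ \phi(\xi_k)+\eta_l\bigr).$$
Thus $w_{kl}-w_{k'l}$ is a multiple of $(1,o(1))$, and $w_{kl}-w_{kl'}$ is a
multiple of $(o(1),1)$. In the rescaled limit, the first coordinate of $w_{kl}$
depends only on $k$ and the second only on $l$. So $u$ is not exotic.
\end{proof}

\section{Examples: exotic filling models}

By proposition \ref{pr:fill}, theorem \ref{th:surgery} follows from the three
families of exotic filling models below. Section \ref{ss:even} proves part (1).
Sections \ref{ss:sp} and \ref{ss:so} prove part (2).

\subsection{Every even dimension}\label{ss:even}

Let $b=2$, so that $n=2a$. In a model, $Q$ is a constant $y_0^2$. If $y_0\neq0$,
the polynomial $x^a-P(x,y_0)$ determines $P$, and it can be any monic polynomial
of degree $a$ whose roots $x_1,\dots,x_a$ have sum zero. The spectrum is made of
the points $\pm(x_k,y_0)$. The numbers $\kappa_k=x_k-y_0$ determine
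$y_0=-\frac1a\sum\kappa_k$ and the $x_k$. So any $a$ distinct numbers $\kappa_k$
with non-zero sum define a model with simple spectrum, near which they are local
coordinates. The spectrum is a product only if the set of the $\kappa_k$ is
symmetric about its mean.

Up to a constant factor, the divided difference
$$g(\zeta)=\sum_k\frac{e^{\kappa_k\zeta}}{\prod_{l\neq k}(\kappa_k-\kappa_l)}
=\frac{\zeta^{a-1}}{(a-1)!}+O(\zeta^a)$$
is the only combination of the $e^{\kappa_k\zeta}$ which vanishes to order $a-1$.
Here $d=a$, so fact \ref{f:sum} shows that $f_u$ is proportional to
\begin{equation}\label{eq:f2}
e^{2y_0t}g(\zeta)+(-1)^ae^{-2y_0t}g(-\zeta).
\end{equation}
All the $n$ exponentials occur in it.

Take for the $\kappa_k$ the $a$ numbers
$$-\tfrac a2-1,\qquad-\tfrac a2+1,\ -\tfrac a2+2,\ \dots,\ \tfrac a2-1.$$
This set is not symmetric about its mean, and (F2) holds. We have $2y_0=1+2/a$,
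and the values of $s$ are the $\pm(\kappa_k+2y_0)$. The largest with the plus
sign is $a/2+2/a$, and the largest with the minus sign is $a/2-2/a$. So (F1)
holds.

The polynomial $(w-1)^{a-1}((a-1)w+1)$ has no term of degree $1$. Setting
$w=e^\zeta$, we see that $g$ is proportional to
$\sinh^{a-1}(\zeta/2)\,\bigl((a-1)e^{-\zeta/2}+e^{-3\zeta/2}\bigr)$. Hence $f_u$
is proportional to $\sinh^{a-1}(\zeta/2)\,h(\zeta)$, where
$$h(\zeta)=(a-1)\sinh\bigl(s_+t-\tfrac{i\theta}2\bigr)
+\sinh\bigl(s_-t-\tfrac{3i\theta}2\bigr),\qquad s_\pm=\tfrac2a\pm\tfrac12.$$
The imaginary part of $h$ is
$$-\sin\tfrac\theta2\,\bigl[(a-1)\cosh s_+t+(1+2\cos\theta)\cosh s_-t\bigr].$$
The bracket is positive, since $|s_-|<s_+$ and $a\geq3$. When $\theta\in2\pi\Z$,
we have $h=\pm\bigl((a-1)\sinh s_+t+\sinh s_-t\bigr)$, which vanishes only at
$t=0$. This proves (F3).

\subsection{Infinitely many models for $\Sp(6,\C)$}\label{ss:sp}

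Let $a=3$ and $b=2$. For $N\in\{\frac52,\frac72,\frac92,\dots\}$, take
$(\kappa_1,\kappa_2,\kappa_3)=(\frac12,-\frac12,-N)$. This set is not symmetric
about its mean, and (F2) holds. Up to sign, the values of $s$ are
$$s_1=\tfrac{2N}3+\tfrac12,\qquad s_2=\tfrac{2N}3-\tfrac12,\qquad
s_3=-\tfrac N3.$$
We have $s_1>s_2>|s_3|$, which gives (F1). By \eqref{eq:f2}, $f_u$ is
proportional to
$$(N-\tfrac12)\sinh\bigl(s_1t+\tfrac{i\theta}2\bigr)
-(N+\tfrac12)\sinh\bigl(s_2t-\tfrac{i\theta}2\bigr)+\sinh(s_3t-iN\theta).$$
The imaginary part of this function is
$$\sin\tfrac\theta2\,\bigl[(N-\tfrac12)\cosh s_1t+(N+\tfrac12)\cosh s_2t\bigr]
-\sin N\theta\,\cosh s_3t.$$
The bracket is at least $2N\cosh s_3t$. As $2N$ is an integer, we have
$|\sin N\theta|<2N|\sin\frac\theta2|$ for $\theta\notin2\pi\Z$. So there is no
zero for such $\theta$.

For $\theta\in2\pi\Z$, the function is proportional to the divided difference of
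$s\mapsto\sinh st$ at $s_1,s_2,s_3$. This equals
$$\sum_{k\geq3\ \mathrm{odd}}h_{k-2}\,\frac{t^k}{k!},\qquad\text{where}\quad
\sum_{k\geq0}h_kw^k=\frac1{(1-s_1w)(1-s_2w)(1-s_3w)}.$$
All the $h_k$ are positive, because $s_1>0$ and $s_2>|s_3|$. So the only zero is
$t=0$, and (F3) holds.

\subsection{Infinitely many models for $\SO(6,3)$}\label{ss:so}

Let $a=b=3$. Then $\cL$ is the space of pairs of linear forms. Adding and
subtracting the two equations of a model, we write them as
$$s(s^2+3\kappa^2)=As+B\kappa,\qquad\kappa(3s^2+\kappa^2)=Cs+D\kappa,$$
where $A,B,C,D$ are linear coordinates on $\cL$. For an integer $N\geq3$, define
$s_1>s_2>0$ by $s_2^2=(N^2-1)/3$ and $s_1^2=s_2^2+3$, and take
$$A=s_1^2,\qquad B=C=0,\qquad D=N^2.$$
This model lies in $\cL_\R$. Its spectrum consists of the nine points
$$(s,\kappa)=(0,0),\quad(\pm s_1,0),\quad(0,\pm N),\quad(\pm s_2,\pm1).$$
As $s_1\neq N$, the coordinate $x$ takes at least five values on it, so it is not
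a product.

To check (F2), consider a first order deformation which fixes all the values of
$\kappa$. The second equation gives $\dot C=0$ at $(s_1,0)$, then $\dot D=0$ at
$(0,N)$, then $\dot s=0$ at $(\pm s_2,1)$. At these two points, the first
equation becomes $\pm s_2\dot A+\dot B=0$. So the deformation is trivial.

Finally, consider
$$\left[\frac{\cosh s_1t-1}{s_1^2}-\frac{\cosh s_2t-1}{s_2^2}\right]
+\frac1{s_2^2}\left[(1-\cos\theta)\cosh s_2t-\frac{1-\cos N\theta}{N^2}\right].$$
This function is a combination of $1$, $\cosh s_1t$, $\cos N\theta$ and
$\cos\theta\cosh s_2t$, and it vanishes to order $4$ at the origin. By fact
\ref{f:sum} it is proportional to $f_u$, and (F1) follows. The first bracket is
non-negative, and positive for $t\neq0$. The second is non-negative, and positive
for $\theta\notin2\pi\Z$, since then
$|\sin\frac{N\theta}2|<N|\sin\frac\theta2|$. This proves (F3) and completes the
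proof of theorem \ref{th:surgery}.

\subsection{The holomorphic lift}\label{ss:holomorphic}

The representation $\rho_{\mathrm{geom}}$ of \cite{Guilloux} corresponds to
$b=1$, with the group $\SL(a,\C)$. A model is then a set of $a$ roots with sum
zero, and its exponential sum is the divided difference of $x\mapsto e^{\zeta x}$
at these roots. This is an entire function of exponential type. If it vanishes
only at $0$, Hadamard's factorisation theorem forces all the roots to be zero. If
the roots are distinct and differ by integers, it is an exponential times a
polynomial in $e^\zeta$. Condition (F3) then forces this polynomial to be
$(e^\zeta-1)^{a-1}$ up to a monomial factor, which is the model of Thurston's
fillings.

So our method gives nothing new around $\rho_{\mathrm{geom}}$, and the existence
of discrete Zariski dense deformations there requires another idea. Another
question is whether theorem \ref{th:surgery} is uniform in $M$: is there
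$\epsilon>0$ such that every closed orientable hyperbolic $3$-manifold with a
geodesic shorter than $\epsilon$ has a Zariski dense Anosov representation in
$\mathrm{PSp}(6,\C)$?

\end{document}
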